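\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand*{\A}{\mathcal{A}}
\newcommand*{\B}{\mathcal{B}}
\newcommand*{\C}{\mathcal{C}}
\newcommand*{\D}{\mathcal{D}}
\newcommand*{\E}{\mathcal{E}}
\newcommand*{\I}{\mathcal{I}}
\newcommand*{\K}{\mathcal{K}}
\renewcommand*{\L}{\mathcal{L}}
\renewcommand*{\O}{\mathcal{O}}
\renewcommand*{\P}{\mathcal{P}}
\newcommand*{\R}{\mathcal{R}}
\newcommand*{\KH}{\mathbb{K}}
\newcommand*{\LH}{\mathbb{L}}
\newcommand*{\red}{\mathsf{r}}
\newcommand*{\weights}{\mathbf{P}}
\newcommand*{\Weyl}{\mathsf{W}}
\newcommand*{\g}{\mathfrak{g}}
\newcommand*{\ptimes}{\mathbin{\hat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
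\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Bost and Connes-Kasparov isomorphisms]{The Bost and Connes-Kasparov isomorphisms for semisimple quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Bost conjecture, with arbitrary coefficients, for all complex semisimple quantum groups. More generally, the categorical assembly map is an isomorphism for a large class of Banach algebra completions of crossed products. Together with a rapid decay estimate this gives the Connes-Kasparov isomorphism for the $q$-deformations of all real forms of a simply connected complex semisimple group.
\end{abstract}

\maketitle

\section{Introduction}

The Connes-Kasparov conjecture, that is, the Baum-Connes conjecture \cite{BCH} for a connected Lie group with trivial coefficients, computes the $K$-theory of the reduced group $C^*$-algebra in terms of a maximal compact subgroup. It was verified for complex semisimple groups by Penington and Plymen \cite{PP} and for linear real ones by Wassermann \cite{Wassermann}, starting from the tempered dual. Lafforgue \cite{Lafforgue} found a different proof, in two steps. He first showed that the assembly map with arbitrary coefficients is an isomorphism if the crossed product is completed in the $L^1$-norm, as conjectured by Bost, or in any similar Banach algebra norm. He then showed that, for trivial coefficients, one such completion has the same $K$-theory as the reduced $C^*$-algebra.

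Semisimple groups have natural quantum analogues. Let $G$ be a simply connected complex semisimple group with maximal compact subgroup $K$. The complex quantum group $G_q$ is the Drinfeld double of $K_q$. Voigt \cite{Voigt} defined an assembly map for $G_q$ with arbitrary coefficients in the framework of Meyer and Nest \cite{MN}. He proved that it is an isomorphism for trivial coefficients, using the description of $C^*_\red(G_q)$ in \cite{MV}, \cite{VY}. For a real form $G_\mathbb{R}$ of $G$, a reduced $C^*$-algebra $C^*_\red(G_{\mathbb{R},q})$ was constructed by De Commer and Dzokou Talla \cite{DC}, \cite{DCDT} from Letzter's quantum symmetric pairs. Apart from complex groups, its representations have been worked out only for $SL(2,\mathbb{R})$. In that case a Connes-Kasparov isomorphism was recently obtained by Gaudillot-Estrada \cite{GE}.

In this paper we carry out both steps of Lafforgue's programme for quantum groups, in every rank. Our first main result, Theorem \ref{main}, states that the assembly map for $G_q$ is an isomorphism for all coefficient algebras and for a general class of Banach completions. This includes the Bost conjecture for $G_q$. Our second main result, Theorem \ref{CK}, is the Connes-Kasparov isomorphism
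$$
K_*(C^*_\red(G_{\mathbb{R},q})) \cong K^*_H(K/H)
$$
for every real form $G_\mathbb{R}$, where $H \subset K$ is its maximal compact subgroup. The proof uses the Plancherel theorem for complex quantum groups, but nothing about the tempered dual of $G_{\mathbb{R},q}$. We do not settle the Baum-Connes conjecture for reduced crossed products with arbitrary coefficients. As for $G$ itself, our results reduce it to a comparison of the $L^1$-completion with the reduced one.

From \cite{Lafforgue} we take the idea of resolving the trivial representation by Banach space representations of small exponential growth. There the resolution comes from a symmetric space or a building, and is compared with Kasparov's $\gamma$-element. Since $G_q$ acts on no such space, we use an abstract projective resolution instead, in the spirit of \cite{Bichon}. We show that it stays exact after completion by constructing a parametrix at infinity in the Weyl chamber. An induction over Levi subgroups, together with the vanishing of the Euler class of the resolution in $K_0(C^*_\red(G_q))$, then takes the place of the $\gamma$-element. The appearance of quantum flag manifolds at infinity goes back to the boundary theory in \cite{INT}, \cite{VV}.

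The paper is organised as follows. Section \ref{secprelim} collects background material. In section \ref{secbanach} we define our completions and their assembly maps. Section \ref{secasymp} treats tensor products with representations of large highest weight, and in section \ref{secres} we construct the resolution and its parametrix. The two main theorems are proved in sections \ref{secbost} and \ref{secreal}.

As for notation, $\LH$ and $\KH$ denote adjointable and compact operators on Hilbert modules, and $\ptimes$ is the projective tensor product of Banach spaces. Coefficient $C^*$-algebras are separable. We write $a \asymp b$ if $a/b$ is bounded above and below by positive constants.

\section{Preliminaries} \label{secprelim}

In this section we fix conventions and state the known results that we need. Our general reference is \cite{VY}.

Let $T \subset K$ be a maximal torus, $\Pi = \{\alpha_i\}$ the set of simple roots, and $\weights \supset \weights^+$ the sets of weights and dominant weights. We write $\rho$ for the half sum of positive roots, $\Weyl$ for the Weyl group, $w_0$ for its longest element, and $\lambda^* = -w_0\lambda$. Since $K_q \cong K_{1/q}$ we assume $0 < q < 1$. The $*$-algebra $U_q(\g)$ is generated by $E_i$, $F_i = E_i^*$, and elements $K_\mu$ for $\mu \in \frac12\weights$, which act on vectors of weight $\nu$ by $q^{(\mu,\nu)}$. With $k_i = K_{\alpha_i/2}$ we use the comultiplication
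$$
\Delta(E_i) = E_i \otimes k_i + k_i^{-1} \otimes E_i.
$$
By \cite[Section 6.1]{Lusztig} there is a Casimir element $\sum_{\nu \in \mathbb{N}\Pi} K_\nu x_\nu$ with the following properties. We have $x_0 = 1$, each $x_\nu$ is a linear combination of monomials $F_{i_1} \cdots F_{i_k} E_{j_1} \cdots E_{j_k}$ with $\sum \alpha_{i_l} = \sum \alpha_{j_l} = \nu$, and on the irreducible module $V(\lambda)$,
\begin{equation} \label{casimir}
\textstyle \sum_\nu K_\nu x_\nu \zeta = q^{|\lambda + \rho|^2 - |\lambda - \beta + \rho|^2} \zeta \qquad \text{for } \zeta \text{ of weight } \lambda - \beta.
\end{equation}

Let $\C$ be a small model of the $C^*$-tensor category of finite dimensional unitary representations of $K_q$. Its morphisms are called intertwiners, and $r_W: \mathbb{C} \rightarrow W \otimes \overline{W}$ is the coevaluation. For $J \subset \Pi$ we call a map $J$-linear if it preserves weights and commutes with $E_i, F_i$ for $\alpha_i \in J$. We write $\C_J(U,V)$ for the space of such maps. Thus $\C_\Pi = \C$.

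The Hopf $*$-algebra $\O = \O(K_q)$ is spanned by the matrix coefficients $u_{\xi,\eta} = \langle \xi, \,\cdot\, \eta \rangle$. Let $\phi$ be its Haar state and $d_\lambda$ the quantum dimension of $V(\lambda)$. With $\varrho = K_{\pm 2\rho}$ for the appropriate sign, we have
\begin{equation} \label{schur}
\phi(u_{\xi,\eta}^* u_{\xi,\eta}) = d_\lambda^{-1} \|\varrho^{1/2}\xi\|^2 \|\eta\|^2, \qquad u_{\xi,\eta}^* = u_{\overline{\varrho^{1/2}\xi},\, \overline{\varrho^{-1/2}\eta}}
\end{equation}
for $\xi, \eta \in V(\lambda)$.

A $G_q$-$C^*$-algebra is a $K_q$-$C^*$-algebra $A$ with nondegenerate equivariant $*$-homomorphisms $A \rightarrow \LH(U \otimes A)$ which are natural and multiplicative in $U \in \C$, see \cite{NV}. The $K_q$-equivariant Hilbert $A$-modules then form a $\C$-bimodule category, with right action $\E \otimes U = \E \otimes_A (U \otimes A)$. If $\E$ is $G_q$-equivariant, for instance if $\E = A$, then $\E \otimes U \cong U \otimes \E$ naturally. By \cite[Section 5]{Voigt}, every $A$ has a cellular approximation $L_q(A) \rightarrow A$ in $KK^{G_q}$. Here $L_q(A)$ lies in the localising subcategory generated by algebras induced from $K_q$, and the cone is zero in $KK^{K_q}$. We put $\P_q = L_q(\mathbb{C})$.

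A Yetter-Drinfeld module is a nondegenerate module over the convolution algebra $\D(G_q) \subset C^*_\red(G_q)$. Equivalently, it is a locally finite weight module with a compatible action of $\O$. The following facts are contained in \cite{VY}, see also \cite{MV} for (b). Part (a) rests on work of Joseph and Letzter.

\begin{theorem} \label{known}
\begin{enumerate}[(a)]
\item Yetter-Drinfeld modules are the same as locally finite weight modules with an equivariant action of the locally finite part $FU_q(\g)$ of $U_q(\g)$. This algebra is Noetherian. Inverting certain normal elements $K_\mu$ in it gives an algebra $U'$ such that $U_q(\g)$ is a crossed product of $U'$ by a finite group.
\item The unitary principal series $\pi_{\mu,t}$ for $(\mu,t) \in \weights \times T$ induce an isomorphism $C^*_\red(G_q) \cong C_0(\weights \times T, \KH)^\Weyl$. The restriction of $\pi_{\mu,t}$ to $K_q$ is induced from the character $\mu$ of $T$. Matrix coefficients of $V(\lambda)$ act by Laurent polynomials in $t$ of degree $O(|\lambda|)$.
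\item The polynomial ring $Z = \mathbb{C}[\weights]^\Weyl$ acts naturally on all Yetter-Drinfeld modules. With a suitable parametrisation it acts on $\pi_{\mu,t}$ by evaluation at $t q^\mu$, and on the trivial module by evaluation at $q^{2\rho}$.
\end{enumerate}
\end{theorem}

\section{Banach completions of crossed products} \label{secbanach}

In this section we define our substitute for Lafforgue's unconditional completions. Up to and including Proposition \ref{properties} we only use that $\C$ is a small rigid $C^*$-tensor category, whose unit need not be simple.

\begin{definition}
A Banach $\C$-algebra $\Phi$ is a family of Banach spaces $\Phi(U,V)$, linearly contravariant in $U \in \C$ and covariant in $V \in \C$, together with natural associative products
$$
\Phi(U,V) \times \Phi(U',V') \rightarrow \Phi(U \otimes U', V \otimes V').
$$
We require $\|a \cdot b\| \leq \|a\| \|b\|$, and $\|S a S'\| \leq \|S\| \|a\| \|S'\|$ for intertwiners $S, S'$. A homomorphism is a natural, multiplicative and uniformly bounded family of linear maps.
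\end{definition}

If $m$ is an object of a $\C$-bimodule category of equivariant Hilbert modules, we let $\Phi_m(U,V)$ be the space of compact equivariant operators $m \otimes U \rightarrow V \otimes m$, with product $a \cdot b = (1 \otimes b)(a \otimes 1)$. This defines $\Phi_Y$ for $Y \in \C$ and $\Phi_A$ for a $G_q$-$C^*$-algebra $A$. The trivial representation of the Levi subgroup attached to $J$ gives $\C_J$. If $B$ and $B'$ are $C^*$-algebras on which $K_q$ acts from opposite sides, the $K_q \times K_q$-equivariant Hilbert module $B \otimes B'$ gives a Banach $\C$-algebra $\Phi_{B,B'}$. For example, $\Phi_{\mathbb{C},\mathbb{C}}(U,V)$ consists of the intertwiners which factor through a trivial representation.

We define composition and trace by
$$
(\Psi \circ \Phi)(U,W) = \int^V \Psi(V,W) \ptimes \Phi(U,V), \qquad \Tr \Phi = \int^U \Phi(U,U).
$$
The coends are the quotients of the $\ell^1$-sums over all objects by the closed span of the elements $aS \otimes b - a \otimes Sb$ and $aS - Sa$, respectively. With factorwise products, $\Psi \circ \Phi$ is a Banach $\C$-algebra and $\Tr \Phi$ is a Banach algebra. Composition is associative with unit $\C$. Composing operators gives isomorphisms
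\begin{equation} \label{absorb}
\Phi_Y \circ \Phi_m \cong \Phi_{Y \otimes m}, \qquad \Phi_m \circ \Phi_Y \cong \Phi_{m \otimes Y}.
\end{equation}
Their inverses are given by Frobenius reciprocity in $Y$, so their norms depend only on $Y$.

\begin{definition}
For Banach $\C$-algebras $\Psi$ and $\Phi$ we set
$$
K^\Psi_*(\Phi) = \varinjlim_Y K_*(\Tr(\Psi \circ \Phi_Y \circ \Phi \circ \Phi_Y)),
$$
where $Y$ runs through an increasing sequence in $\C$ into which every object embeds.
\end{definition}

Note that $K^\Psi_*(\Phi \ptimes D) = K^{\Psi \ptimes D}_*(\Phi)$ for every Banach algebra $D$.

\begin{prop} \label{properties}
The functor $K^\Psi_*$ has the following properties.
\begin{enumerate}[(a)]
\item It is invariant under bounded, pointwise continuous homotopies and additive on orthogonal homomorphisms. Homomorphisms into $\Phi$ which are conjugate by partial isomorphisms in $\Phi(\mathbb{C},\mathbb{C})$ induce the same map.
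\item Every closed ideal in $\Phi$ gives a six-term exact sequence.
\item It commutes with inductive limits along contractive homomorphisms.
\item If $m'$ is a countable direct sum of direct summands of objects $Y \otimes m \otimes Y$, then $\Phi_m \rightarrow \Phi_{m \oplus m'}$ induces an isomorphism.
\end{enumerate}
\end{prop}

\proof Write $\A(\Phi) = \Tr(\Psi \circ \Phi_Y \circ \Phi \circ \Phi_Y)$. The algebra $\Phi(\mathbb{C},\mathbb{C})$ acts on $\A(\Phi)$ by multipliers, and $\A$ commutes with colimits of Banach spaces. Hence (a) and (c) follow from the corresponding properties of Banach algebra $K$-theory.

Let $\Phi' \subset \Phi$ be a closed ideal. Then $\A(\Phi) \rightarrow \A(\Phi/\Phi')$ is surjective, and its kernel $\mathcal{J}$ is the closure of the image of $j: \A(\Phi') \rightarrow \A(\Phi)$. Moreover $\A(\Phi')$ is a bimodule over $\A(\Phi)$ with $j(x)x' = xx' = xj(x')$. If $1 + j(x)$ has inverse $1 + y$, then $1 + x$ has inverse $1 - x - xy$. The same holds for matrices. By the density theorem \cite[Th\'eor\`eme A.2.1]{Bost}, the map $\A(\Phi') \rightarrow \mathcal{J}$ is therefore an isomorphism in $K$-theory. This proves (b).

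By (c) it suffices to prove (d) for finite sums. In that case each of the two sequences $Y \otimes m \otimes Y$ and $Y \otimes (m \oplus m') \otimes Y$ embeds cofinally into the other. The induced maps in $K$-theory do not depend on the choice of embeddings, so the claim follows from \eqref{absorb}. \qed

For a $G_q$-$C^*$-algebra $A$ we abbreviate $K^\Psi_*(A) = K^\Psi_*(\Phi_A)$. If $\E$ is a $G_q$-equivariant Hilbert $A$-module then $\Phi_{\KH(\E)} \cong \Phi_\E$. Hence $K^\Psi_*$ is a stable, exact homotopy functor. By the universal property \cite[Theorem 4.5]{Voigt} it defines a homological functor on $KK^{G_q}$, and this functor commutes with countable direct sums.

\begin{definition}
The assembly map for $\Psi$ with coefficients in $A$ is the map
$$
\mu^\Psi_A: K^\Psi_*(L_q(A)) \rightarrow K^\Psi_*(A)
$$
induced by the cellular approximation.
\end{definition}

The basic example is $\Psi = \C$ with the norm $\|S\| = \tr(\varrho |S|)$. Singular value decomposition shows that $\Tr(\Psi \circ \Phi)$ is then the completion of $\bigoplus_\lambda \Phi(V(\lambda), V(\lambda))$ in the norm $\sum_\lambda d_\lambda \|a_\lambda\|$. For $\Phi = \Phi_{Y \otimes A}$ this direct sum is, up to reversing products, the corner of the algebraic crossed product given by the $K_q$-types in $Y$. The summands correspond to the double cosets of $K_q$, and the norm is the $L^1$-norm. We therefore write $K^\Psi_*(A) = K_*(L^1(G_q,A))$ in this case.

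In a covariant representation $a_\lambda$ acts as a quantum partial trace of its product with a unitary. So the $L^1$-norm dominates the $C^*$-norm, and there is a natural map $K_*(L^1(G_q,A)) \rightarrow K_*(G_q \ltimes_\red A)$. If $A$ is induced from a $K_q$-$C^*$-algebra $B$, then Proposition \ref{properties}(d) allows us to replace $\Phi_A$ by $\Phi_{B,\mathbb{C}}$. Only finitely many $\lambda$ then contribute for each $Y$, and both sides equal $K_*(K_q \ltimes B)$. Hence the $L^1$-assembly map has the same domain as the one in \cite{Voigt}, and the latter factors through it.

\section{Asymptotics of tensor products} \label{secasymp}

In this section we show that tensoring with $V(\lambda)$ turns $J$-linear maps into approximate intertwiners, provided that
$$
\delta = \delta_J(\lambda) = \max_{\alpha_i \notin J} q^{(\lambda,\alpha_i)}
$$
is small. We consider modules $M = W' \otimes V(\lambda) \otimes W$, where $W, W' \in \C$ are fixed and $\lambda$ varies. A vector is \emph{near the top} if its weights lie within a fixed distance of $\lambda$. Constants may depend on all fixed data, but never on $\lambda$. We put $\tilde{E}_i = q^{(\lambda,\alpha_i)/2} E_i$ and $\tilde{F}_i = \tilde{E}_i^*$.

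\begin{lemma} \label{gap}
The operators $\tilde{E}_i$ and $\tilde{F}_i$ are uniformly bounded near the top. If $\zeta \in M$ is near the top and orthogonal to all highest weight vectors, then $\|\zeta\| \leq C \sum_i \|\tilde{E}_i \zeta\|$, and $\zeta = \sum_i \tilde{F}_i \zeta_i$ with $\|\zeta_i\| \leq C \|\zeta\|$.
\end{lemma}

\proof The highest weights of $M$ are at bounded distance from $\lambda$, so we may assume $M = V(\lambda)$. Boundedness follows from the formulas for $U_q(\mathfrak{sl}_2)$. Let $\zeta$ have weight $\lambda - \beta$ with $\beta \neq 0$. Since $|\lambda - \beta| \leq |\lambda|$, the exponent in \eqref{casimir} is at least $2(\rho,\beta) > 0$. On the left hand side, $q^{(\lambda,\nu)} x_\nu$ is a fixed polynomial in the $\tilde{F}_i$ and $\tilde{E}_i$. Hence $(1 - q^{2(\rho,\beta)}) \|\zeta\| \leq C \sum_i \|\tilde{E}_i \zeta\|$. The last claim follows by taking adjoints. \qed

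For $f \in \C_\emptyset(U,V)$ let $\theta_M(f): U \otimes M \rightarrow V \otimes M$ be the intertwiner which is given on highest weight vectors by the compression of $f \otimes 1$. It is natural in $M$. Moreover $\|\theta_M(f)\| \leq \|f\|$ and $\theta_M(f^*) = \theta_M(f)^*$, and $\theta_M$ is a bimodule map over $\C$.

\begin{lemma} \label{theta}
Let $f \in \C_J(U,V)$.
\begin{enumerate}[(a)]
\item Near the top we have $\theta_M(f) = f \otimes 1 + O(\delta)$.
\item A unit highest weight vector of weight $\lambda + \mu$ in $U \otimes V(\lambda)$ has distance $O(\delta)$ from $\bigoplus_{\beta \in \mathbb{N}J} U_{\mu + \beta} \otimes V(\lambda)$.
\end{enumerate}
\end{lemma}

\proof Near the top of $U \otimes M$ we have
\begin{equation} \label{leading}
\tilde{E}_i = k_i^{-1} \otimes \tilde{E}_i + q^{(\lambda,\alpha_i)/2} E_i \otimes k_i,
\end{equation}
and the second term is $O(q^{(\lambda,\alpha_i)})$. Hence $f \otimes 1$ commutes with all $\tilde{E}_i$ and $\tilde{F}_i$ up to $O(\delta)$. The first inequality in Lemma \ref{gap} gives (a) on highest weight vectors. The second gives it near the top, by descending induction on the weight.

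In (b), let $\zeta_\beta$ be the component of the vector in $U \otimes V(\lambda)_{\lambda - \beta}$. By \eqref{leading} and Lemma \ref{gap} we have $\|\zeta_\beta\| \leq C \sum_i q^{(\lambda,\alpha_i)} \|\zeta_{\beta - \alpha_i}\|$ for $\beta \neq 0$. Induction on $\beta$ shows that $\zeta_\beta = O(\delta)$ unless $\beta \in \mathbb{N}J$. \qed

The norm of an intertwiner is attained on highest weight vectors, and these are near the top. For $J$-linear maps $f, g$ we therefore obtain, up to $O(\delta)$ in operator norm,
\begin{equation} \label{rules}
\begin{gathered}
\theta_M(gf) \approx \theta_M(g)\theta_M(f), \qquad \theta_{M \otimes W}(f) \approx \theta_M(f) \otimes 1, \\
\theta_M(f \otimes g) \approx (1 \otimes \theta_M(g))\, \theta_{U' \otimes M}(f),
\end{gathered}
\end{equation}
where $U'$ is the domain of $g$.

The automorphism $E_i \leftrightarrow F_i$, $K_\mu \mapsto K_{-\mu}$ reverses the comultiplication. Compression of $1 \otimes f$ to lowest weight vectors thus gives intertwiners $\theta'_M(f): M \otimes U \rightarrow M \otimes V$. They satisfy the mirror images of Lemma \ref{theta} and \eqref{rules} for $J^*$-linear maps, with the same $\delta = \delta_J(\lambda)$.

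As a first application we pass from $K_q$ to $T$. The use of the Pittie-Steinberg theorem for this purpose is familiar from the classical case \cite{MNcompact}.

\begin{prop} \label{flag}
Let $F$ be a stable, exact homotopy functor on $K_q$-$C^*$-algebras which commutes with countable direct sums. If $F_*(\mathbb{C}) = 0$ then $F_*(C(K_q/T)) = 0$.
\end{prop}

\proof Let $\chi: R(T) \rightarrow R(K)$ be given by the Weyl character formula. The ring $R(T)$ has an $R(K)$-basis $e^{\mu_w}$ indexed by $\Weyl$, and the pairing $\chi(ab)$ is perfect, see \cite{Steinberg} and \cite[Proposition 1.6]{KL}. Let $b_w$ be the dual basis.

Let $\lambda$ run through the weights $n\rho + \mu_w$ with $n$ large. By \eqref{rules} for $J = \emptyset$, the maps $\theta_{V(\lambda)}$ define an equivariant $*$-homomorphism $\O(K_q/T) \rightarrow \prod \LH(V(\lambda))/\bigoplus \LH(V(\lambda))$. Since $K_q$ is coamenable we obtain an equivariant extension
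$$
0 \rightarrow \textstyle\bigoplus_\lambda \LH(V(\lambda)) \rightarrow B \stackrel{\pi}{\rightarrow} C(K_q/T) \rightarrow 0.
$$
By assumption $F(\pi)$ is an isomorphism. We show that it is zero.

Evaluation gives classes $\ev_\lambda \in KK^{K_q}(B,\mathbb{C})$. Using the reciprocity $KK^{K_q}(A, C(K_q/T)) \cong KK^T(A,\mathbb{C})$ from \cite{NV}, we define
$$
\pi_n = \pi - \sum_w e^{-n\rho} b_w \ev_{n\rho + \mu_w} \in KK^T(B,\mathbb{C}).
$$
The terms in the sum factor through $\mathbb{C}$ in $KK^{K_q}$, so $F(\pi_n) = F(\pi)$.

For $\nu \in \weights$ let $f \in \C_\emptyset(U,U)$ be the projection onto a vector of weight $\nu$. Then $\theta(f)$ is a projection modulo the ideal, and it lifts to a class $y_\nu \in K_0^{K_q}(B)$. Lemma \ref{theta} gives $\ev_\lambda(y_\nu) = \chi(e^{\lambda + \nu})$ for large $n$, while $\pi(y_\nu) = e^\nu$. Thus $\pi_n(y_\nu) = 0$ for large $n$. The same is true for classes coming from the ideal.

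The algebra $C(K_q/T)$ has a $T$-equivariant composition series whose $|\Weyl|$ subquotients are algebras of compact operators \cite{NT}. So $B$ is $KK^T$-equivalent to a direct sum of copies of $\mathbb{C}$, and $K_0^T(C(K_q/T))$ is free of rank $|\Weyl|$. The classes $y_{\mu_w}$ are linearly independent modulo the ideal, because the matrix $\chi(e^{n\rho + \mu_v + \mu_w})$ is invertible. As $R(T)$ is a domain, it follows that each $y \in K_0^T(B)$ is killed by $\pi_n$ for large $n$. The $\pi_n$ are therefore the components of a class in
$$
KK^T(B, \textstyle\bigoplus_n \mathbb{C}) \cong KK^{K_q}(B, \bigoplus_n C(K_q/T)).
$$
Since $F$ commutes with direct sums, every element of $F_*(B)$ is killed by $F(\pi_n) = F(\pi)$ for large $n$. \qed

\section{A resolution of the trivial representation} \label{secres}

In this section we construct a complex which plays the role of the cochain complex of a building, and we study it in weighted supremum norms.

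For $Q \in \C$ consider the $U_q(\g)$-modules $X(Q)_\lambda = \Hom(V(\lambda), V(\lambda) \otimes Q)$. Let $X(Q)$ be their direct sum and $\overline{X}(Q)$ their product. An element $x \in \overline{X}(Q)$ extends to a natural family of linear maps $x_M: M \rightarrow M \otimes Q$ for $M \in \C$. The space $\overline{X}(Q)$ is the dual of the free Yetter-Drinfeld module $P(Q) = \O \otimes Q^*$.

Right multiplication by $a \in \O \otimes \Hom(Q,Q')$ is an $\O$-linear map $P(Q') \rightarrow P(Q)$. Its transpose has the form
\begin{equation} \label{right}
(R_a x)_M = (1 \otimes s)(x_{M \otimes W} \otimes 1)(1 \otimes r_W)
\end{equation}
for some $W \in \C$ and a linear map $s: W \otimes Q \otimes \overline{W} \rightarrow Q'$. We have $R_a R_b = R_{ab}$. We call $a$ $J$-invariant if $s$ can be chosen $J$-linear. This is equivalent to $J$-linearity of $R_a$, and also to $J$-linearity of the map $Q'^* \rightarrow P(Q)$. In particular, $P(Q)$ is projective with respect to maps which are both $\O$-linear and $J$-linear. For $J = \Pi$ we say that $a$ is invariant. The invariant elements of $\O \otimes \End(Q)$ form a corner in a matrix algebra over $\D(G_q)$.

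\begin{lemma} \label{resolution}
There is a graded module $Q = Q_0 \oplus \cdots \oplus Q_N$ with weights in the root lattice and $Q_0 = \mathbb{C}$, together with invariant idempotents $p_k \in \O \otimes \End(Q_k)$ and an invariant element $d$ of degree one, such that $p_0 = 1$ and
$$
0 \rightarrow P(Q_N) p_N \stackrel{d}{\rightarrow} \cdots \stackrel{d}{\rightarrow} P(Q_0) p_0 \rightarrow \mathbb{C} \rightarrow 0
$$
is exact, the last map being the counit. Moreover $\sum_k (-1)^k [p_k] = 0$ in $K_0(C^*_\red(G_q))$.
\end{lemma}

\proof We use Theorem \ref{known}. Since $FU_q(\g)$ is Noetherian, the trivial module has a resolution by modules $P(Q_k)$, possibly of infinite length. The algebra $U_q(\g)$ has finite global dimension by the PBW theorem, hence so does $U'$. The elements $K_\mu$ act invertibly on $\mathbb{C}$, so $\mathbb{C}$ has finite flat dimension over $FU_q(\g)$. Some syzygy is therefore projective over $FU_q(\g)$. It also splits off equivariantly, because homomorphisms between finitely generated equivariant $FU_q(\g)$-modules form a semisimple $U_q(\g)$-module. This gives the resolution.

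For $z \in Z$ the chain map $z - z(q^{2\rho})$ is null-homotopic. So the complex is exact in $\pi_{\mu,t}$ unless $t q^\mu$ is conjugate to $q^{2\rho}$. Now $C^*_\red(G_q)$ is a direct sum of ideals indexed by $\mu \in \weights^+$. For $\mu \neq 2\rho$ the complex is exact in all irreducible representations of this ideal, so its Euler class vanishes there. The ideal for $\mu = 2\rho$ is $C(T,\KH)$, and the $p_k$ are Laurent polynomials in it. Finitely generated projective $\mathbb{C}[\weights]$-modules are stably free, so the Euler class is determined by its rank. The rank is zero since the complex is exact for $t \neq 1$. \qed

We put $p = \sum_k p_k$, so that $d = pdp$. We write $X = X(Q)$ and $\overline{X} = \overline{X}(Q)$, and we denote $R_d, R_p, R_{p_k}$ simply by $d, p, p_k$. Let $\ell$ be the operator of multiplication by $|\lambda|$. For $t \geq 0$ let $X^t$ be the operator space completion of $X$ in the norm $\sup_\lambda e^{-t|\lambda|} \|x_\lambda\|$.

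\begin{lemma} \label{growth}
Let $x \in pX^t$ be a cocycle of positive degree which lies in a finite dimensional $U_q(\g)$-submodule of $\overline{X}$. Then $x$ is a coboundary in $pX^{t'}$ for some $t'$.
\end{lemma}

\proof We filter $\O$ by $|\lambda|$ and polynomial rings by degree. Call a linear map tame if it sends degree $\leq r$ to degree $\leq C(r + 1)$, with norm at most $C^{r + 1}$. The usual norms on these spaces all give the same notion. Every homomorphism $g$ between finitely generated free $Z$-modules has a tame linear generalised inverse $\sigma$, meaning $g \sigma g = g$. Indeed, division of a monomial by a Gr\"obner basis is a recursion with bounded branching, whose depth is linear in the degree.

Let $M_k$ be the sum of the isotypic components of $P(Q_k) p_k$ for the finitely many types dual to those of $x$. By Theorem \ref{known}, the principal series give a tame $Z$-linear embedding $\pi$ of $M_{k - 1}$ into a finite sum of copies of $\mathbb{C}[\weights]$. The latter is tamely isomorphic to a finitely generated free $Z$-module. In particular all $M_k$ are finitely generated, and there is a tame surjection $g: Z^n \rightarrow M_k$.

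Write $\partial: M_k \rightarrow M_{k - 1}$ for the differential, and let $\sigma$ be a tame generalised inverse of $\pi \partial g$. Then $\sigma' = g \sigma \pi$ is tame, and $\partial \sigma' \partial = \partial$ because $\pi$ is injective. If $x$ has degree $k \geq 1$ then it vanishes on $\ker \partial$ by exactness. Hence $x$ is the coboundary of the functional $x \circ \sigma'$, extended by zero on the other isotypic components. This functional has exponential growth. \qed

The next lemma is the analogue of the fact that the split torus contracts the unipotent radical of a parabolic subgroup.

\begin{lemma} \label{contraction}
Let $\mu \in \weights^+$ be orthogonal to $J$, and let $u = u_{v,v}$ for a unit highest weight vector $v \in V(\mu)$. There are $J$-invariant elements $h_n$ and $b_n$ of degrees $-1$ and $0$ such that
$$
d h_n + h_n d = p - u^n b_n \qquad (n \geq 0),
$$
and such that $(b_n)$ is a bounded sequence in a finite dimensional space.
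\end{lemma}

\proof Let $U^{\leq 0}$ and $U^{\geq 0}$ be the Borel subalgebras of $U_q(\g)$. We embed $\O$ into the algebra $(U^{\leq 0} \otimes U^{\geq 0})^*$ by $a(y \otimes y') = a(yy')$. There $u$ is a tensor product of characters, hence invertible. By the formula for the comultiplication, $\sigma(a) = u^{-1} a u$ multiplies the component of $a$ of degree $(-\beta,\beta')$ by $q^{(\mu, \beta + \beta')} \leq 1$. Each $a \in \O$ has only finitely many components. So $(\sigma^n(a))$ is a bounded sequence in the span of $a, \sigma(a), \dots, \sigma^m(a)$ for some $m$. For $j \leq m$ we have $u^m \sigma^j(a) = u^{m - j} a u^j \in \O$. Thus $a u^n = u^{n - m} a_n$, with $(a_n)$ bounded in a finite dimensional subspace of $\O$.

Call a sequence of matrices admissible if it has the form $u^{n - m} a_n$ for $n \geq m$, where the $a_n$ are $J$-invariant and bounded in a finite dimensional space. Left multiplication by $u$ is $J$-linear and injective on $P(Q)$. By the previous paragraph, admissible sequences are therefore stable under multiplication by fixed invariant elements on either side.

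We construct admissible chain maps $\psi_n = (\psi^k_n)$ with $\psi^0_n = u^n$, by induction on $k$. Given $\psi^k_n$, write $d \psi^k_n = u^{n - m} c_n$. The rows of $c_n$ are cycles in the augmented complex. By exactness $c_n = c'_n d$, where $c'_n = c'_n p_{k + 1}$ is $J$-invariant and depends linearly on $c_n$. Then $\psi^{k + 1}_n = p_{k + 1} u^{n - m} c'_n$ is admissible and $\psi_n^{k + 1} d = d \psi_n^k$. The counit of $u$ is $1$, so $\psi_n$ lifts the identity of $\mathbb{C}$. By projectivity it is $J$-invariantly homotopic to $p$. It remains to shift the index $n$. \qed

We now introduce the operators which will form the boundary at infinity. A bounded family of intertwiners $S_\lambda: U \otimes V(\lambda) \rightarrow V \otimes V(\lambda)$ defines an operator
$$
L_S: X \rightarrow \LH(U,V) \otimes X, \qquad (L_S x)_\lambda = (S_\lambda \otimes 1) x_{U \otimes V(\lambda)}.
$$
We may also view $L_S$ as a $U_q(\g)$-linear map $X \otimes U \rightarrow V \otimes X$. Its completely bounded norm on $X^0$ is at most $\sup_\lambda \|S_\lambda\|$.

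Let $\Omega$ be the spherical simplex of dominant unit vectors. For $\xi \in \Omega$ let $J(\xi) \subsetneq \Pi$ be the set of simple roots orthogonal to $\xi$. Put $\xi_\lambda = \lambda/|\lambda|$, with $\xi_0$ chosen arbitrarily. A \emph{symbol} is a continuous map $f: \Omega \rightarrow \C_\emptyset(U,V)$ such that $f(\xi)$ is $J(\xi)$-linear for all $\xi$. We let $L(f) = L_S$ for $S_\lambda = \theta_{V(\lambda)}(f(\xi_\lambda))$.

An operator is \emph{banded} if it is completely bounded on $X^0$ and only connects blocks $X_\lambda$ at bounded distance. A banded operator is \emph{negligible} if the completely bounded norm of its component with values in the block $\lambda$ tends to zero. To check negligibility it is enough to consider sequences $\lambda \rightarrow \infty$ with $\xi_\lambda \rightarrow \xi$. Along these $\delta_{J(\xi)}(\lambda) \rightarrow 0$, and we may replace $f(\xi_\lambda)$ by $f(\xi)$. Thus \eqref{rules} shows that $f \mapsto L(f)$ is multiplicative up to negligible operators.

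For a banded operator $D$ put $D^{(t)} = e^{-t\ell} D e^{t\ell}$. Let $e^{t\xi}$ act on vectors of weight $\mu$ by $e^{t(\xi,\mu)}$. Since $|\lambda + \mu| - |\lambda| \rightarrow (\xi,\mu)$, Lemma \ref{theta}(b) gives
\begin{equation} \label{twist}
L(f)^{(t)} \equiv L(f e^{t\xi}) \quad \text{modulo negligible operators.}
\end{equation}
A $U_q(\g)$-linear banded operator on $X$ is \emph{pseudolocal} if its commutators with all $L(f)$ are negligible. By \eqref{twist} this property passes from $D$ to $D^{(t)}$.

If $a$ is $J^*$-invariant, let $R'_a$ be the $U_q(\g)$-linear operator obtained by replacing $1 \otimes s$ with $\theta'_M(s)$ in \eqref{right}. Then $R'_a = R_a$ for invariant $a$. By the mirror image of \eqref{rules} we have $R'_a R'_b = R'_{ab} + O(\delta_J(\lambda))$ on the block $\lambda$. The commutator of $L_S$ and $R'_a$ is the map
\begin{equation} \label{commutator}
x \mapsto \bigl(\theta'_{V \otimes V(\lambda)}(s)(S_\lambda \otimes 1) - (1 \otimes \theta'_{V(\lambda)}(s))(S_{V(\lambda) \otimes W} \otimes 1)\bigr) y_\lambda,
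\end{equation}
where $y_\lambda = (x_{U \otimes V(\lambda) \otimes W} \otimes 1)(1 \otimes r_W)$ and $S$ is extended by naturality. Using \eqref{rules} and its mirror image we conclude that $R_a$ is pseudolocal for invariant $a$. Likewise $\psi(\xi_\lambda) R'_a$ is pseudolocal whenever $\psi \in C(\Omega)$ is supported in the open set where $J(\xi) \subset J$.

\begin{prop} \label{parametrix}
Let $0 < \epsilon \leq t$. There is a pseudolocal operator $h = php$ of degree $-1$ such that $k = p - dh - hd$ is the sum of an operator involving only finitely many blocks and an operator of completely bounded norm less than $1$ on both $X^\epsilon$ and $X^t$. The cohomology of the complex $pX^\epsilon$ is spanned by the constant family $(\id_{V(\lambda)})$ in degree $0$.
\end{prop}

\proof Fix $\xi \in \Omega$ and put $J = J(\xi)$. Choose $0 \neq \mu \in \weights^+$ orthogonal to $J^*$. Then $(\xi,\mu^*) > 0$. Apply Lemma \ref{contraction} to $\mu$ and $J^*$.

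Let $f$ be the projection onto the highest weight line of $W = V(\mu)$. It is $J^*$-linear. The map $s$ which represents $u$ in \eqref{right} satisfies $s = s(f \otimes 1 \otimes 1)$ and $\|s\| \, \|(f \otimes 1) r_W\| = 1$. By naturality $x_{M \otimes W}$ commutes with $\theta'_M(f)$. For $M = V(\lambda)$ we thus have, up to $O(\delta_J(\lambda))$,
$$
(R'_u x)_\lambda \approx \theta'_M(s)\, (x_{M \otimes W}\, \theta'_M(f) \otimes 1)\, \theta'_M((f \otimes 1) r_W).
$$
By the mirror image of Lemma \ref{theta}(b), the operator $\theta'_M(f)$ is approximately the projection onto the summand $V(\lambda - \mu^*)$. Hence there are $c > 0$ and a neighbourhood of $\xi$ with the following property. For large $\lambda$ with direction in this neighbourhood, the component of $R'_u$ at $\lambda$ has completely bounded norm at most $e^{-c\epsilon}$ on both $X^\epsilon$ and $X^t$. The operators $R'_{b_n}$ are uniformly bounded on both spaces. So for a suitable $n$, and after shrinking the neighbourhood, the components of $p - d R'_{h_n} - R'_{h_n} d$ at such $\lambda$ have norm at most $1/2$.

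Cover $\Omega$ by finitely many of these neighbourhoods, and combine the operators $R'_{h_n}$ by a partition of unity $\psi_j(\xi_\lambda)$. The functions $\psi_j(\xi_\lambda)$ commute with $d$ up to negligible operators. We may assume $h_n = p h_n p$, so compressing the result by $p$ changes it only by a negligible operator. This gives $h$.

It follows that $p - k$ is Fredholm on $pX^\epsilon$ and $pX^t$. By the Neumann series, if $y \in pX^t$ and $(p - k)y \in X^\epsilon$, then $y \in X^\epsilon$. So the generalised eigenspace of $k$ for the eigenvalue $1$ is the same in both spaces. It is a finite dimensional subcomplex and $U_q(\g)$-submodule, with a contractible complement. Thus $pX^\epsilon \rightarrow pX^t$ is a quasi-isomorphism. Since $t$ is arbitrary, Lemma \ref{growth} shows that the cohomology vanishes in positive degrees. In degree $0$ the only cocycles in $\overline{X}$ are the multiples of the counit. \qed

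\section{The Bost conjecture} \label{secbost}

In this section we prove our first main result. Let us call $\Psi$ \emph{acyclic} if $K^\Psi_*(\Phi_{\mathbb{C},\mathbb{C}} \ptimes D) = 0$ for every Banach algebra $D$. If $\Psi$ is acyclic then so is $\Psi \ptimes D$.

\begin{lemma} \label{torus}
If $\Psi$ is acyclic then $K^\Psi_*(\C_\emptyset) = 0$.
\end{lemma}

\proof For nuclear $B'$ the functor $B \mapsto K^\Psi_*(\Phi_{B,B'})$ is of the kind considered in Proposition \ref{flag}, and similarly in the other variable. Applying that proposition and then its mirror image gives $K^\Psi_*(\Phi_{m_0}) = 0$ for $m_0 = C(K_q/T) \otimes C(T \backslash K_q)$. The corresponding bimodule category is that of $\weights \times \weights$-graded Hilbert spaces, with $m_0$ a line in degree $(0,0)$.

Now let $B$ be a $C^*$-algebra with an action of the discrete group $\weights$. The $\weights$-graded Hilbert $B$-modules form a bimodule category over the representations of $T$, hence over $\C$. Here the right action of a weight $\nu$ shifts the grading and twists by the automorphism $\nu$. As in section \ref{secbanach}, $B \mapsto K^\Psi_*(\Phi_B)$ is a homological functor on $KK^\weights$ which commutes with direct sums. For $B = C_0(\weights)$ the bimodule category is the one above, so the functor vanishes by Proposition \ref{properties}(d). Since $\weights$ is free abelian, $\mathbb{C}$ lies in the localising subcategory generated by $C_0(\weights)$, see \cite{MN}. For $B = \mathbb{C}$ we have $\Phi_B = \C_\emptyset$. \qed

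\begin{prop} \label{levi}
If $\Psi$ is acyclic then $K^\Psi_*(\C_I) = 0$ for every $I \subset \Pi$.
\end{prop}

\proof We use induction on $I$, for all acyclic $\Psi$ simultaneously. The case $I = \emptyset$ is Lemma \ref{torus}.

Let $I \neq \emptyset$. We apply section \ref{secres} to the simply connected semisimple group $G_I$ with simple roots $I$. From now on $X, d, p_k, \ell$ and $\Omega$ refer to this group. An object of $\C$ is a $U_q(\g_I)$-module, with an additional grading given by the projections of its weights to $I^\perp$. A map is $I$-linear if and only if it respects both structures. We give $X$ the trivial additional grading. The operators $\theta_M(f)$ and $L(f)$ preserve this grading whenever $f$ does.

\emph{The boundary.} The continuous maps $f$ on $\Omega$ with $f(\xi) \in \C_{J(\xi)}(U,V)$ form a Banach $\C$-algebra $\Phi_\partial$. The faces of $\Omega$ give a finite filtration of $\Phi_\partial$ whose subquotients are iterated suspensions of $\C_J$ for $J \subsetneq I$. By Proposition \ref{properties} and the induction hypothesis,
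\begin{equation} \label{boundary}
K^\Psi_*(\Phi_\partial \ptimes D) = 0 \quad \text{for every Banach algebra } D.
\end{equation}

\emph{Three extensions.} We consider three norms on banded $I$-linear operators $X \otimes U \rightarrow V \otimes X$. The norm $\|\cdot\|_\infty$ is the completely bounded norm of the associated map $X^0 \rightarrow \LH(U,V) \otimes X^0$. The norm $\|\cdot\|_2$ is the operator norm for the inner product on $X$ given by the Haar weight. The norm $\|\cdot\|_\cap$ is the maximum of these two. For $j \in \{\infty, 2, \cap\}$ let $\L_j$ be the completion of the operators of finite norm. This is a Banach $\C$-algebra, with product defined as for $\Phi_m$. On $\L_j(\mathbb{C},\mathbb{C})$ this product is opposite to composition, which makes no difference below.

Let $\K_j \subset \L_j$ be the closure of the operators involving only finitely many blocks. This is an ideal. A finite sum $X'$ of blocks is an $I$-linear summand of an object of $\C$. On $\LH(U,V) \otimes \End(X')$ the three norms are equivalent, with constants depending only on $X'$. Hence, by parts (c) and (d) of Proposition \ref{properties}, the inclusion $\iota: \C_I \rightarrow \K_j$ given by the line $X(Q_0)_0$ induces an isomorphism on $K^\Psi_*$.

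The Hilbert space completion of $X$ is the unitary representation of $G_{I,q}$ induced from $Q$. In particular $L_{\id}: X \otimes U \rightarrow U \otimes X$ is unitary, so that $\|L_S\|_2 \leq \sup_\lambda \|S_\lambda\|$. Moreover, the operators $R_a$ with $a$ invariant generate a corner $\R$ of a matrix algebra over $C^*_\red(G_{I,q})$. The errors in \eqref{rules} and \eqref{commutator} are given by intertwiners of small norm, so they are negligible for $\|\cdot\|_2$ as well. For each $j$ we thus obtain a contractive homomorphism $L: \Phi_\partial \rightarrow \L_j/\K_j$ which commutes with these operators $R_a$.

Let $D_j$ be the commutant of the image of $L$ in $(\L_j/\K_j)(\mathbb{C},\mathbb{C})$. Let $\mathcal{T}_j$ be the pullback of $\L_j \rightarrow \L_j/\K_j$ along the product map $\Phi_\partial \ptimes D_j \rightarrow \L_j/\K_j$. Every operator whose class lies in $D_j$ defines an element of $\mathcal{T}_j(\mathbb{C},\mathbb{C})$. By \eqref{boundary} and exactness,
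\begin{equation} \label{iota}
\iota_*: K^\Psi_*(\C_I) \rightarrow K^\Psi_*(\mathcal{T}_j)
\end{equation}
is an isomorphism. These isomorphisms are compatible with the canonical maps $\mathcal{T}_\infty \leftarrow \mathcal{T}_\cap \rightarrow \mathcal{T}_2$.

\emph{The Euler class in the Hilbert space norm.} Viewing $f \in \C_I(U,V)$ as a constant symbol gives a homomorphism $c: \C_I \rightarrow \mathcal{T}_j$, namely $c(f) = (L(f), f \otimes 1)$. By \eqref{commutator} it commutes exactly with $R_a$ for invariant $a$. We claim that
\begin{equation} \label{eulerzero}
\textstyle\sum_k (-1)^k (p_k c)_* = 0.
\end{equation}
By \eqref{iota} it suffices to prove this for $j = 2$. We are free to add summands to $Q$ on which $p$ is zero. We may take their weights in the root lattice, since $C^*_\red(G_{I,q})$ decomposes according to the classes of weights modulo this lattice. By Lemma \ref{resolution} we may thus assume that $\sum_k (-1)^k [p_k] = 0$ in $K_0(\R)$. Since $\R$ commutes with $c$ in $\mathcal{T}_2$, the claim follows from Proposition \ref{properties}(a).

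\emph{The Euler class in the supremum norm.} Fix $\epsilon > 0$. Let $\C_I^\epsilon$ be $\C_I$ with the norm $\|f e^{\epsilon\ell}\|$, where $\ell$ acts on the $U_q(\g_I)$-isotypic component of type $\lambda$ by $|\lambda|$. This is a Banach $\C$-algebra because $|\cdot|$ is subadditive under tensor products. By \eqref{twist}, the formula
$$
c_t(f) = (L(f)^{(t)}, f e^{t\xi} \otimes 1), \qquad 0 \leq t \leq \epsilon,
$$
defines a homotopy of contractive homomorphisms $\C_I^\epsilon \rightarrow \mathcal{T}_\infty$. The homomorphism $c_t$ commutes with $p_k^{(t)}$ and $d^{(t)}$. Hence \eqref{eulerzero} gives $\sum_k (-1)^k (p_k^{(\epsilon)} c_\epsilon)_* = 0$.

We now compute this sum using exactness, and we drop the superscripts $(\epsilon)$. Consider the Banach algebra of operators in $\L_\infty(\mathbb{C},\mathbb{C})$ whose classes lie in $D_\infty$. It contains the operators $h$ and $k$ from Proposition \ref{parametrix}. The Riesz idempotent of $k$ at $1$ lies in $\K_\infty$, and $p - k$ is invertible on its complement. We split the remaining finite dimensional complex equivariantly. This gives elements $h'$ and $e$ of the algebra with
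$$
dh' + h'd = p - e, \qquad h'h' = h'e = eh' = de = ed = 0,
$$
where $e \in \K_\infty(\mathbb{C},\mathbb{C})$ is an idempotent of rank one onto the cohomology.

As $c_\epsilon$ commutes with $d$, it is triangular with respect to the orthogonal idempotents $dh'$, $e$ and $h'd$. Scaling the off-diagonal entries to zero is a bounded homotopy. So $(p_k c_\epsilon)_*$ is the sum of the maps induced by the three diagonal parts in degree $k$. The operators $d$ and $h'$ conjugate the part for $h'd$ in degree $k$ to the part for $dh'$ in degree $k + 1$. These parts cancel in the alternating sum, which leaves $(e c_\epsilon e)_* = 0$.

The cohomology is spanned by the constant family, so $e c_\epsilon(f) e = f \otimes e$. The range of $e$ is a trivial module, so this homomorphism is conjugate to $\iota$. By \eqref{iota}, the canonical map $K^\Psi_*(\C_I^\epsilon) \rightarrow K^\Psi_*(\C_I)$ is therefore zero for every $\epsilon > 0$. But $\C_I$ is the inductive limit of the $\C_I^\epsilon$ as $\epsilon \rightarrow 0$. Proposition \ref{properties}(c) gives $K^\Psi_*(\C_I) = 0$. \qed

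\begin{theorem} \label{main}
Let $G_q$ be a complex semisimple quantum group. For every Banach $\C$-algebra $\Psi$ and every $G_q$-$C^*$-algebra $A$ the assembly map
$$
\mu^\Psi_A: K^\Psi_*(L_q(A)) \rightarrow K^\Psi_*(A)
$$
is an isomorphism. In particular, $G_q$ satisfies the Bost conjecture with coefficients:
$$
K_*(G_q \ltimes_\red L_q(A)) \cong K_*(L^1(G_q,A)).
$$
\end{theorem}

\proof Let $N$ be the cone of $L_q(A) \rightarrow A$, and put $\Psi' = \Psi \circ \Phi_N$. Since $N \otimes Y \cong Y \otimes N$, formula \eqref{absorb} gives $\Phi_N \circ \Phi_Y \cong \Phi_Y \circ \Phi_N$. Hence $K^{\Psi'}_*(\Phi) \cong K^\Psi_*(\Phi_N \circ \Phi)$ for all $\Phi$. Moreover $\Phi_N \circ \Phi_{\mathbb{C},\mathbb{C}} \cong \Phi_{N,\mathbb{C}}$, since both sides assign to $(U,V)$ the space $\Phi_N(U^{K_q}, V)$.

For every $D$ the functor $B \mapsto K^\Psi_*(\Phi_{B,\mathbb{C}} \ptimes D)$ factors through $KK^{K_q}$, where $N$ is zero. So $\Psi'$ is acyclic. Proposition \ref{levi} for $I = \Pi$ yields $K^\Psi_*(N) = K^{\Psi'}_*(\C) = 0$. \qed

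\section{Real semisimple quantum groups} \label{secreal}

In this section we deduce the Connes-Kasparov isomorphism for real forms. Let $H \subset K$ be the fixed point group of an involution, and let $G_\mathbb{R}$ be the real form of $G$ with maximal compact subgroup $H$. Let $\I \subset U_q(\g)$ be the standard quantum symmetric pair subalgebra. It is a left coideal $*$-subalgebra which deforms the enveloping algebra of $H$. For $V \in \C$ we write $V^\I$ for the space on which $\I$ acts by the counit, and $v[\nu]$ for the component of weight $\nu$ of a vector $v$.

We need the following results of Letzter \cite{Letzter1}, \cite{Letzter2}. They are proved there for an indeterminate $q$. For part (a) with numerical $q$ see also \cite{DCM}, \cite{DC}. Part (b) then specialises by continuity.

\begin{theorem} \label{letzter}
There is a sublattice $\Lambda \subset \weights$ on which the restricted Weyl group $\Weyl_\Lambda$ acts without nonzero fixed vectors, with longest element $w_0|_\Lambda$ and fundamental domain $\Lambda^+ = \Lambda \cap \weights^+$, such that the following holds.
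\begin{enumerate}[(a)]
\item The space $V(\lambda)^\I$ is zero for $\lambda \notin \Lambda^+$. For $\lambda \in \Lambda^+$ it is a line depending continuously on $q \in (0,1]$, and a unit vector $v_\lambda$ in it satisfies $v_\lambda[\lambda] \neq 0$.
\item There is a character $t: \Lambda \rightarrow \mathbb{C}^\times$ such that $\sum_\nu t(\nu) \|v_\lambda[\nu]\|^2 e^\nu$ lies in $\mathbb{C}[\Lambda]^{\Weyl_\Lambda}$ for all $\lambda \in \Lambda^+$.
\end{enumerate}
\end{theorem}

The elements $u_{v,\eta}$ with $v \in V^\I$ span a $*$-subalgebra $\B = \O_q(H \backslash K)$ of $\O$, on which $U_q(\g)$ acts through $\eta$. Let $\I_c$ be the direct sum of the matrix algebras of the irreducible $\I$-modules which occur in objects of $\C$. The convolution algebra of $G_{\mathbb{R},q}$ is the smash product $\B \I_c$. It acts on $L^2(\B) \otimes Y$ for each $Y \in \C$, with $\B$ acting on the first factor and $\I$ acting diagonally. Its completion in these representations is $C^*_\red(G_{\mathbb{R},q})$, see \cite{DC}, \cite{DCDT}. For $q = 1$ one obtains $H \ltimes C(H \backslash K)$.

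We begin with a version of Harish-Chandra's estimate for the function $\Xi$.

\begin{lemma} \label{HC}
We have $\|\varrho^{1/2} v_\lambda\| = 1$ and $\|\varrho^{1/4} v_\lambda\|^2 \leq e^{o(|\lambda|)} d_\lambda^{-1/2}$ for $\lambda \in \Lambda^+$.
\end{lemma}

\proof Let $\hat{v}_\lambda$ be the multiple of $\varrho^{1/4} v_\lambda$ whose component of weight $\lambda$ is a unit vector. Put $\varphi_\lambda = \sum_\nu \|\hat{v}_\lambda[\nu]\|^2 e^\nu$. By Theorem \ref{letzter}(b), all $\varphi_\lambda$ become invariant after twisting by one character $t'$, which we may replace by its absolute value. Since $\B$ is closed under adjoints, \eqref{schur} shows that $\hat{v}_{\lambda^*}$ is proportional to the conjugate of $\hat{v}_\lambda$. So the same holds for $t'^{-1}$. Comparing the coefficients on the orbit of $\lambda$ shows that $t'$ is $\Weyl_\Lambda$-invariant, hence trivial.

Thus the $\varphi_\lambda$ form a unitriangular basis of $\mathbb{C}[\Lambda]^{\Weyl_\Lambda}$. Invariance under $w_0$ gives $\|\varrho^{1/4} \hat{v}_\lambda\| = \|\varrho^{-1/4} \hat{v}_\lambda\|$, which is the first claim.

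Put $\Xi(\lambda) = \|\hat{v}_\lambda\|^2$. The components of $\varrho^{1/4} v_\lambda$ of weights $\lambda$ and $w_0\lambda$ have the same norm, and for one of them this norm is at most $q^{(\rho,\lambda)/2}$. So $\|\varrho^{1/4} v_\lambda\|^2 \leq \Xi(\lambda) q^{(\rho,\lambda)}$. As $d_\lambda \leq \dim V(\lambda)\, q^{-2(\rho,\lambda)}$, it remains to show that $\Xi$ grows subexponentially.

The orthogonal projection of $\hat{v}_\mu \otimes \hat{v}_\lambda$ onto $V(\lambda + \mu)$ is $\hat{v}_{\lambda + \mu}$, up to a phase. Hence $\varphi_{\lambda + \mu} \leq \varphi_\lambda \varphi_\mu$ coefficientwise, and $\Xi$ is submultiplicative. Since $\Lambda^+$ is finitely generated it suffices to consider $\Xi_n = \Xi(n\mu)$ for a fixed $\mu \neq 0$.

Let $J$ be the set of simple roots orthogonal to $\mu$, and let $f$ be the projection onto the highest weight line of $V(\mu)$. By Lemma \ref{theta}, the projection of $V(\mu) \otimes V(n\mu)$ onto $V((n + 1)\mu)$ agrees near the top with $f \otimes 1$, up to an error which is exponentially small in $n$. So the numbers $c_n(\beta) = \|\hat{v}_{n\mu}[n\mu - \beta]\|$ satisfy
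$$
|c_{n + 1}(\beta) - c_n(\beta)| \leq C_\beta\, \delta_J(n\mu) \max_{\beta' \leq \beta} c_n(\beta').
$$
It follows that $e^{-n\mu} \varphi_{n\mu}$ converges coefficientwise.

Write $\prod_{\nu \in \Weyl_\Lambda \mu}(z - e^\nu) = \sum_{k = 0}^m a_k z^k$ and put $\psi_n = \sum_k a_k \varphi_{(n + k)\mu}$. Since $e^\mu$ is a root of this polynomial, $e^{-n\mu} \psi_n$ tends to zero coefficientwise. A product $\varphi_\lambda \varphi_{\lambda'}$ is a combination of those $\varphi_\nu$ with $V(\nu) \subset V(\lambda) \otimes V(\lambda')$. Therefore
$$
\psi_n = \sum_\eta b_n(\eta) \varphi_{n\mu + \eta},
$$
where $\eta$ runs through a fixed finite set. Choose $l$ with $l\mu + \eta \in \Lambda^+$ for all these $\eta$. Then $\varphi_{n\mu + \eta} \leq \varphi_{l\mu + \eta}\, \varphi_{(n - l)\mu}$. So each coefficient of $e^{-n\mu} \varphi_{n\mu + \eta}$ is bounded in $n$, and unitriangularity gives $b_n(\eta) \rightarrow 0$. Evaluating $\psi_n$ at the identity of the torus we obtain
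$$
\sum_{k = 0}^m (-1)^{m - k} \binom{m}{k} \Xi_{n + k} = o(\Xi_{n - l}).
$$
This is a linear recurrence whose companion matrices converge to a matrix of spectral radius $1$. Hence $\Xi_n \leq e^{o(n)}$. \qed

We equip $V^\I$ with the norm $\|\varrho^{1/4} v\|$ and define
$$
\Psi_q(V,W) = \overline{V^\I} \ptimes W^\I.
$$
This is a Banach $\C$-algebra under the tensor product, because $\I$ is a coideal and $\varrho$ is group-like.

\begin{prop} \label{RD}
For $0 < q \leq 1$ there is a canonical isomorphism $K^{\Psi_q}_*(\mathbb{C}) \cong K_*(C^*_\red(G_{\mathbb{R},q}))$.
\end{prop}

\proof For $Y, Y' \in \C$ put $\R(Y,Y') = \Hom_\I(Y, \B \otimes Y')$. Then $\R_Y = \R(Y,Y)$ is a subalgebra of $\B \otimes \LH(Y)^{\mathrm{op}}$. It is the corner of a matrix algebra over $\B\I_c$ which corresponds to the projective module $\B \otimes Y$. In the representation $L^2(\B) \otimes Y'$ this corner acts by left multiplication on the $L^2$-completion of $\R(Y,Y')$. We write $\|\cdot\|_{Y'}$ for the resulting $C^*$-seminorm. The reduced norm is the supremum of these seminorms, and $K_*(C^*_\red(G_{\mathbb{R},q}))$ is the direct limit of the $K$-groups of the completed corners.

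For $v \in V^\I$, $w \in W^\I$ and an intertwiner $S: Y \otimes W \rightarrow V \otimes Y'$ define $[v,S,w] \in \R(Y,Y')$ by
$$
[v,S,w](y) = (u_{v,\,\cdot} \otimes 1) S(y \otimes w).
$$
Frobenius reciprocity gives $\Hom_\I(Y, V \otimes Y') \cong (\overline{Y} \otimes V \otimes Y')^\I$. So each $x \in \R(Y,Y')$ is uniquely a finite sum $\sum [v_\lambda, S_{\lambda\mu}, v_\mu]$, where $|\lambda - \mu|$ is bounded in terms of $Y$ and $Y'$. For $Y' = Y$ this identifies the algebra $\R_Y$ with the algebraic coend underlying $\A_Y = \Tr(\Psi_q \circ \Phi_Y)$.

In what follows constants depend only on $Y$ and $Y'$. Let $\kappa$ be the automorphism $u_{v,\eta} \mapsto u_{v,\varrho^{1/2}\eta}$ of the algebra $\B$. The terms for different $\mu$ are orthogonal in $\overline{Y} \otimes V(\lambda) \otimes Y'$. So \eqref{schur} and the first part of Lemma \ref{HC} give
\begin{equation} \label{ltwo}
\|x\|_2^2 \asymp \sum_{\lambda,\mu} d_\lambda^{-1} \|S_{\lambda\mu}\|^2 \asymp \|\kappa(x)\|_2^2.
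\end{equation}
Hence $\|x\|_{Y'} \leq C \|\kappa(x)\|$ for $x \in \R_Y$, with the norm of $C(K_q) \otimes \LH(Y)^{\mathrm{op}}$ on the right. In $C(K_q)$ we have $\|u_{\xi,\eta}\| \leq \|\xi\| \|\eta\|$. Applying this to the adjoint as well and interpolating gives $\|u_{\xi,\eta}\| \leq \|\varrho^{1/4}\xi\| \|\varrho^{-1/4}\eta\|$. Therefore
$$
\|[v,S,w]\|_{Y'} \leq C \|\varrho^{1/4} v\| \|S\| \|\varrho^{1/4} w\|,
$$
so that each seminorm $\|\cdot\|_{Y'}$ is continuous on $\A_Y$.

Conversely, suppose that $x$ only involves $|\lambda| \leq r$. The number of terms is polynomial in $r$, and $d_\lambda \asymp d_\mu$ for each of them. By Lemma \ref{HC} and \eqref{ltwo},
$$
\|x\|_{\A_Y} \leq \sum_{\lambda,\mu} \|\varrho^{1/4} v_\lambda\| \|S_{\lambda\mu}\| \|\varrho^{1/4} v_\mu\| \leq e^{o(r)} \|x\|_2 \leq e^{o(r)} \|x\|_Y.
$$
For $q = 1$ the same estimates hold, since then $\varrho = 1$ and $d_\lambda$ is polynomial in $\lambda$.

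Applying this to powers shows that the spectral radius of $x \in \R_Y$ in $\A_Y$ is at most $\|x\|_Y$. For $x^*x$ this gives $\|x\|_{Y'} \leq \|x\|_Y$, so that $\|\cdot\|_Y$ is the reduced norm. Thus $\A_Y$ maps continuously and densely into the completed corner, and this map preserves the spectral radii of matrices over $\R_Y$. Such a map is an isomorphism in $K$-theory, see \cite[Lemme 1.7.2]{Lafforgue} or \cite{Nica}. We conclude by taking the limit over $Y$. \qed

We can now define the assembly map for $G_{\mathbb{R},q}$ and identify its domain.

\begin{theorem} \label{CK}
For every real form $G_\mathbb{R}$ of $G$ the assembly map
$$
\mu^{\Psi_q}_\mathbb{C}: K^{\Psi_q}_*(\P_q) \rightarrow K_*(C^*_\red(G_{\mathbb{R},q}))
$$
is an isomorphism, and its domain is independent of $q \in (0,1]$. Consequently
$$
K_*(C^*_\red(G_{\mathbb{R},q})) \cong K_*(H \ltimes C(H \backslash K)) = K^*_H(K/H).
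$$
\end{theorem}

\proof For $q < 1$ the first claim follows from Theorem \ref{main} and Proposition \ref{RD}. For $q = 1$ it holds because $\P_1 \rightarrow \mathbb{C}$ is invertible \cite[Theorem 5.6]{Voigt}.

Let ${\bf K} \subset {\bf G}$ be the continuous fields over $[0,1]$ from \cite{Voigt}, with fibers $K_{q^t} \subset G_{q^t}$. The cellular approximation $\P \rightarrow C[0,1]$ in $KK^{\bf G}$ has the fibers $\P_{q^t} \rightarrow \mathbb{C}$. The restriction of $C_0({\bf G}/{\bf K})$ to ${\bf K}$ is Morita equivalent to a direct sum of copies of $C[0,1]$. So $\P$ lies in the localising subcategory generated by $C_0({\bf G}/{\bf K})$.

The representations of ${\bf K}$ form a rigid $C^*$-tensor category whose unit has endomorphism algebra $C[0,1]$. By Theorem \ref{letzter}(a), the continuous sections of the spaces $\Psi_{q^t}(V,W)$ form a Banach algebra ${\bf \Psi}$ over this category. The constructions of section \ref{secbanach} give a homological functor $K^{\bf \Psi}_*$ on $KK^{\bf G}$, with natural evaluation maps $K^{\bf \Psi}_*(A) \rightarrow K^{\Psi_{q^t}}_*(A_t)$. Both sides commute with direct sums. It therefore suffices to show that evaluation is an isomorphism for $A = C_0({\bf G}/{\bf K})$.

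By Proposition \ref{properties}(d) we may replace $\Phi_A$ by $\Phi_{\mathbb{C},\mathbb{C}}$. For fixed $Y$ only finitely many irreducible objects then contribute to the coend. The resulting algebra is the section algebra of a bundle of finite dimensional algebras. Up to reversing products, its fiber is the tensor product of $\End_\I(Y)$ with the algebra of equivariant endomorphisms of the $\B$-module $\B \otimes Y$. Both factors are semisimple. Hence the bundle is locally trivial, and evaluation at each point is an isomorphism in $K$-theory. \qed

If $H$ and $K$ have the same rank then $K^*_H(K/H) = R(H) \otimes_{R(K)} R(H)$, concentrated in degree zero. Theorem \ref{CK} then gives $K_0(C^*_\red(G_{\mathbb{R},q})) \cong R(H) \otimes_{R(K)} R(H)$ and $K_1(C^*_\red(G_{\mathbb{R},q})) = 0$. For $SL(2,\mathbb{R})$ these are the groups obtained in \cite{GE}.

\end{document}
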